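\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Mot}{\mathrm{Mot}}
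\newcommand{\CH}{\mathrm{CH}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\gys}{\mathrm{gys}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tw}[1]{\langle #1\rangle}

\title{Tate Classes on Elliptic Surfaces via Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, with the aim of expressing special values of zeta functions through algebraic cycles, we prove that the determinant of $H^2$ of an elliptic surface over a finite field of odd characteristic is spanned by an algebraic class. It follows that, over any even degree extension of the ground field, the Tate conjecture for such a surface cannot fail by exactly one class. No semi-simplicity of Frobenius is assumed. In particular, over such an extension the Birch and Swinnerton-Dyer conjecture holds for an elliptic curve of arbitrary rank as soon as its analytic rank, or its Selmer corank, exceeds its Mordell--Weil rank by at most one. We also treat simple zeros of twists by representations of symmetric groups.
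\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Where Things Stand}
Let $X$ be a smooth projective surface over the field $k$ with $q$ elements. Let $\varphi$ be Frobenius on $H^2(\overline X,\Ql(1))$, for a prime $\ell\nmid q$. If $\rho(X)$ is the Picard number, then
\begin{equation}\label{ineq}
\rho(X)\le \dim\ker(\varphi-1)\le -\ord_{s=1}\zeta(X,s).
\end{equation}
Equality on the right is Tate's semi-simplicity conjecture in this degree. Milne \cite{Mil86} assumed it in order to write the leading coefficient of $\zeta(X,s)$ as an Euler characteristic. Hyslop \cite{Hys} and Mondal \cite{Mon} have since redefined that Euler characteristic so that the assumption is unnecessary.

These formulae are cohomological and produce no cycles. The formula one would really like is that of Artin and Tate, in terms of the Brauer group and the N\'eron--Severi lattice. By Tate \cite{Tat66a} and Milne \cite{Mil75}, it holds, together with semi-simplicity, once the left inequality in \eqref{ineq} is an equality. This equality is the Tate conjecture for $X$. The gap on the left is the corank of $\mathrm{Br}(X)[\ell^\infty]$.

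For elliptic surfaces, the Tate conjecture is equivalent to the Birch and Swinnerton-Dyer conjecture for the generic fiber. Heegner points prove it in analytic rank at most one \cite{YZ19,Qiu}, but they are torsion in higher rank. Yun and Zhang \cite{YZ17,YZ19} found substitutes in every rank, which are cycles on moduli of shtukas and not points. Logan and Weinstein \cite{LW} conjectured that these moduli are related by correspondences to powers of the surface, and proved this for two legs in conductor of degree four. They pointed out that their conjecture, with expected properties of the Yun--Zhang cycles, would make the determinant of the Selmer group algebraic.

\subsection{Enter the Determinant}
From now on $q$ is a power of an odd prime $p$. Let $C/k$ be a smooth projective geometrically connected curve of genus $g$ with function field $K$. Let $E/K$ be an elliptic curve and $X\to C$ its minimal regular model. We write $T\subseteq H^2(\overline X,\Ql(1))$ for the orthogonal complement of the divisor classes.

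\begin{theorem}[\S\ref{untwist}]\label{A}
Let $r=\dim T$. The line $\bigwedge^rT\subseteq H^{2r}(\overline X^r,\Ql(r))$ is spanned by the class of an algebraic cycle.
\end{theorem}

The same then holds for the determinant of all of $H^2$. Determinant classes are a standard test for the Hodge and Tate conjectures (see \cite{Voi}). Over a finite field we can contract them against Frobenius, and this produces divisors.

\begin{theorem}[\S\ref{final}]\label{B}
Let $k'/k$ be a finite extension of even degree. Then the corank of $\mathrm{Br}(X_{k'})[\ell^\infty]$ is not $1$. Consequently, if
\[
\dim H^2(\overline X,\Ql(1))^{\mathrm{Gal}(\overline k/k')}\le \rho(X_{k'})+1,
\]
then the Tate conjecture, semi-simplicity at the eigenvalue $1$, and the Artin--Tate formula all hold for $X_{k'}$.
\end{theorem}

\subsection{Special Value Formulae in Arbitrary Rank}
For the generic fiber this reads as follows.

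\begin{corollary}\label{C}
Let $k'/k$ have even degree, and put $K'=Kk'$. Suppose that $\ord_{s=1}L(E/K',s)$, or merely the corank of $\mathrm{Sel}_{\ell^\infty}(E/K')$, is at most $\operatorname{rank}E(K')+1$. Then both equal $\operatorname{rank}E(K')$, the group $\Sha(E/K')$ is finite, and the Birch and Swinnerton-Dyer formula holds. The same is true with $K'=K$ if $L(E/K,s)\ne0$ at $q^{-s}=-q^{-1}$.
\end{corollary}

Thus in analytic rank $r$, the existence of $r-1$ independent points forces one more. Because determinants are multiplicative, we also reach Artin twists which are neither abelian nor dihedral.

\begin{corollary}\label{D}
Let $K_1/K$ be a Galois extension with group $\Gamma$ and constant field $k$. Let $\tau$ be a rational representation of $\Gamma$ which is a difference of permutation representations, for example any representation of a symmetric group. If $k'/k$ has even degree and $L(E/Kk',\tau,s)$ has a simple zero at $s=1$, then $(E(K_1k')\otimes\tau)^\Gamma$ is one-dimensional.
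\end{corollary}

\begin{remark}
The even degree enters because the determinant of $T$ does not separate the eigenvalues $1$ and $-1$ of $\varphi$. Over $K$ itself, we prove only that the coranks of $\Sha$ for $E$ and for its constant quadratic twist cannot add up to $1$. We prove nothing about coranks $\ge2$, or in characteristic $2$.
\end{remark}

\subsection{Where the Cycle Comes From}
In \S3 we construct correspondences from shtukas with $n$ legs to the $n$th power of the elliptic curve. This is the form of the Logan--Weinstein conjecture that we need (Theorem \ref{mod}). We start from Drinfeld's modular parametrization and repeatedly double the number of legs, using a cycle version of Shimizu's theta lift \cite{Shi}. The kernel is a motivic form of Lysenko's theta sheaf \cite{Lys} for a tensor product of three rank two bundles, in the spirit of Kontsevich's multiplication kernels \cite{Kon}. Extracting cycles from such kernels by Frobenius traces, and comparing their different models, are ideas of Feng--Yun--Zhang \cite{FYZ} and Feng--Khan \cite{FK}. We recall what we need in \S2.

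In \S4 we compute the relevant piece of the motive of shtukas by Poisson summation. This is the functional equation of Godement--Jacquet \cite{GJ}, used in the way Deligne used Riemann--Roch to find the determinant of cohomology of a rank one local system \cite{BE}. A moving quadratic twist removes all degenerate terms, and we then let the twist degenerate. We do not use the Yun--Zhang cycles.

\subsection{Conventions and Notation}
Cohomology is geometric and $\ell$-adic, and we often suppress Tate twists. A class is \emph{algebraic} if it is a $\Ql$-linear combination of cycle classes. We write $\DM(S)$ for \'etale motives with coefficients in $\Q$ or $\Lambda=\Q(\zeta_p)$, with their six operations and $\ell$-adic realization (\cite{Ayo}; see \cite{FK} for stacks). We put $\tw m=(m)[2m]$, and write $h$ and $h_c$ for motivic cohomology complexes without and with compact support. We fix a nontrivial character $\psi\colon k\to\Lambda^\times$, and let $\AS$ be the Artin--Schreier motive on $\mathbb A^1$ with trace function $\psi$. The $q$-Frobenius of a $k$-scheme is $F$, and $\omega=\Omega^1_C$.

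\section{Gauss Motives and Traces}

In this section we collect the formal tools from which our correspondences are built.

\subsection{Gauss Motives}
Let $\pi\colon V\to S$ be a vector bundle with a quadratic form $\beta$, possibly degenerate, whose polar form is $b$. We define $\G(V)=\pi_!\beta^*\AS$. A subbundle $W$ of corank $c$ gives restriction and Gysin maps
\[
\res\colon\G(V)\to\G(W),\qquad \gys\colon\G(W)\to\G(V)\tw c.
\]
These are transitive and satisfy base change for transverse subbundles. The composite $\gys\circ\res$ is multiplication by the top Chern class of $V/W$.

Call a subbundle $I\subseteq V$ \emph{reducing} if $\beta|_I=0$ and $b$ induces a surjection $V\to I^*$. Restricting to $I^\perp$ and integrating along $I$ gives
\[
\rho_I\colon\G(V)\to\G(I^\perp/I)\tw{-\operatorname{rk}I}.
\]
This is an isomorphism, since $\beta$ is a nonconstant affine function on every coset of $I$ outside $I^\perp$, and $h_c(\mathbb A^1,\AS)=0$. These isomorphisms are transitive in $I$.

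\begin{lemma}\label{gauss}
\begin{enumerate}
\item Let $V\subseteq V'$ be a subbundle with the induced form. Let $I\subseteq V$ and $I'\subseteq V'$ be reducing, with $I=I'\cap V$ on fibers and $V\to I'^*$ surjective. Then $W=(V\cap I'^\perp)/I$ is a subbundle of both $I^\perp/I$ and $I'^\perp/I'$, and $\rho_{I'}\circ\gys=\gys\circ\res\circ\rho_I$.
\item Let $I,J\subseteq V$ be reducing. Suppose that $I_0=I\cap J$ is a subbundle and that $b$ pairs $I/I_0$ and $J/I_0$ perfectly. Then $I^\perp/I=(I+J)^\perp/I_0=J^\perp/J$, and $\rho_I=c\rho_J$ for a nonzero constant $c$ depending only on the rank of $I/I_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The subbundles $V$ and $I'^\perp$ are transverse. So restriction to $I'^\perp$ turns $\gys$ into the Gysin map of $V\cap I'^\perp\subseteq I'^\perp$. Gysin maps and integration along fibers are both instances of the covariance of $\pi_!\pi^!$. Hence following this map by integration along $I'$ is the same as integrating along $I$ and then applying the Gysin map of $W\subseteq I'^\perp/I'$. Finally, integration along $I$ commutes with restriction to $W$.

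(2) By transitivity we may assume $I_0=0$. Then $I\oplus J$ is a hyperbolic orthogonal summand of $V$, and $\rho_I,\rho_J$ come from two trivializations of the invertible motive $\G(I\oplus J)$. Their ratio is a locally constant scalar, and Zariski locally the hyperbolic bundle is constant.
\end{proof}

\subsection{Traces of Correspondences}
Let $S$ be a smooth $k$-scheme and $\Theta\in\DM(S)$ a constructible motive. Let $p_1,p_2\colon H\to S$ be maps with $p_2$ smooth. Since $dF=0$, the locus $H^F=\{Fp_1=p_2\}$ is smooth of dimension $\delta=\dim H-\dim S$. Put $c=(Fp_1,p_2)$. As $F^*\Theta=\Theta$, a morphism $u\colon p_1^*\Theta\to p_2^*\Theta\tw m$ is a section of $c^!(\mathbb D\Theta\boxtimes\Theta)\tw{m-\delta}$. Evaluation along the diagonal gives its Lefschetz--Verdier trace
\[
\tr(u)\in\CH^m(H^F)_\Lambda .
\]
Traces are defined in the same way for maps to $p_2^!\Theta$ when $p_2$ is not smooth. We use two general facts, due to Varshavsky \cite{Var07} for sheaves and proved for motives in \cite{Jin} and \cite[\S\S4--7, Theorem 7.5.1]{FK}.
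\begin{itemize}
\item[(T1)] Traces commute with proper pushforward.
\item[(T2)] If $Z\subseteq S$ is closed and $p_1^{-1}Z=p_2^{-1}Z$, then $c$ is contracting near $Z$. Hence the fixed points over $Z$ are open and closed in $H^F$, and the trace there is the trace of the restriction of $u$ to $Z$.
\end{itemize}

\begin{proposition}\label{trace}
\begin{enumerate}
\item We have $\tr(\alpha u)=\alpha\cdot\tr(u)$ for $\alpha\in\CH^*(H)$. If $f\colon H'\to H$ is a map with $p_2f$ smooth, then $\tr(f^*u)=f^*\tr(u)$.
\item Let $\Theta=\G(V)$. Let $W$ be a subbundle of both $p_1^*V$ and $p_2^*V$ on which the two forms agree, and let $u=\gys\circ\res$. Let $W^F$ be the intersection of $W\to V\times V$ with the graph of Frobenius, with its refined intersection class. Then $W^F$ is finite over $H^F$, the form $\beta$ takes values in $k$ on it, and $\tr(u)$ is the pushforward of $\sum_{a\in k}\psi(a)[W^F_{\beta=a}]$.
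\end{enumerate}
\end{proposition}
\begin{proof}
(1) The first claim is immediate from the definition. For the second, apply the natural transformation $f^*\tw{\dim H'-\dim H}\to f^!$ to the morphism $c^!(\mathbb D\Theta\boxtimes\Theta)\to c^!\Delta_*\mathbb D\Lambda$. On the source it gives $u\mapsto f^*u$, because $p_2$ and $p_2f$ are smooth. On the target it gives the refined Gysin map. This is ordinary pullback, since both fixed loci are smooth of the expected dimension.

(2) The map $u$ is the pushforward of a correspondence supported on $\PP(W\oplus\mc O)$, acting on the extension by zero of $\beta^*\AS$ to $\PP(V\oplus\mc O)$. The hyperplane at infinity has the same preimage under both projections. By (T2), the fixed points at infinity are open and closed and contribute zero. So $W^F$ is proper and affine over $H^F$. On $W^F$ we have $\beta^q=\beta$, and the motive is smooth of rank one. The local term there is the intersection class multiplied by $\psi(\beta)$. Now apply (T1).
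\end{proof}

\section{Shtukas and Powers of the Elliptic Curve}\label{sec3}

In this section we assume that $E$ has split multiplicative reduction at a point $\infty\in C(k)$. Let $\n$ be the conductor, $U=C\smallsetminus\n$, and $\mc E\to U$ the elliptic scheme. Let $\mc F$ be the local system $H^1(\mc E/U)$. Its geometric monodromy is Zariski dense in $\mathrm{SL}_2$, and almost all fibers of $\mc E$ are ordinary.

\subsection{Recollections on Shtukas}
A \emph{flagged bundle} is a rank two bundle $A$ on $C\times S$ with a subsheaf $A^-\supseteq A(-\n)$ such that $A/A^-$ is invertible on $\n\times S$. Near a point of $\n$ with local equation $\nu$, it has a basis $t_0,t_1$ with $A^-=\langle t_0,\nu t_1\rangle$. Its Atkin--Lehner twist is $wA=A^-(\n)$, with $(wA)^-=A$. Performing this twist only at $\infty$ gives $A(\frac12\infty)$.

For $n$ even or $n=1$, consider chains of flagged bundles
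\[
A_0\subset A_1\subset\dots\subset A_n\cong F^*A_0(\tfrac n2\infty),
\]
where $A_i/A_{i-1}$ has length one at a \emph{leg} $x_i\in U$. Let $\Sht_n\to U^n$ be the $\mathrm{PGL}_2$ version of this moduli problem, in which everything is taken up to twists by line bundles.

By a \emph{lift} of $\Sht_n$ we mean a version with honest vector bundles and $\deg A_0$ fixed. In a lift, each inclusion may point in either prescribed direction, with the twist at $\infty$ adjusted to match degrees. We may also add a trivialization along a divisor away from the legs. By Lang's theorem, a lift is proper, \'etale and surjective over the part of $\Sht_n$ where $\deg A_0$ has the given parity.

We use the following facts.
\begin{itemize}
\item[(S1)] $\Sht_n$ is a separated Deligne--Mumford stack, smooth of relative dimension $n$ over $U^n$. Bounding the instability of $A_0$ exhausts it by open substacks of finite type. For $n>0$ its generic fiber has finitely many components. See \cite{Var04} and \cite[\S7.1]{YZ17}. We write $\mc H_n^j$ for the colimit of the degree $j$ cohomology sheaves with compact support of these open substacks.
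\item[(S2)] For $n$ even, $\mc H^j_n$ is a filtered colimit of lisse sheaves on $U^n_{\overline k}$, and its monodromy factors through $\pi_1(U_{\overline k})^n$ \cite{Xue}.
\item[(S3)] Forgetting the intermediate $A_i$ and the order of the legs is smooth locally the Springer map for torsion sheaves. So $S_n$ acts on the pushforward of $\Ql$, with invariants $\Ql$, and $\mc H_n^j$ is $S_n$-equivariant. Over $x_i=x_{i+1}$, the locus $A_{i+1}=A_{i-1}(x_i)$ is a $\PP^1$-bundle over $\Sht_{n-2}\times U$, with normal bundle of degree $-2$ on the fibers. It identifies $\mc H^{j-2}_{n-2}$ with the $(-1)$-eigenspace of the transposition $s_i$. See \cite{Lau} and \cite{Laf}.
\item[(S4)] Some component of the generic fiber of $\Sht_1$ has a nonconstant map to $E$. This is the modularity theorem of Drinfeld and Zarhin; see \cite{GR} and \cite[\S1]{LW}.
\end{itemize}
Let $n$ be even. Over the locus where $x_{2i-1}=x_{2i}$ for all $i$, iterating (S3) attaches to each $o\in\Sht_0$ a substack $P_o$, whose fibers are products of $n/2$ projective lines.

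\subsection{Parametrizations}
A cycle $\gamma\in\CH^n(\Sht_{n,\overline k}\times_{U^n}\mc E^n)_\Q$ induces a map of sheaves $\gamma_*\colon\mc H_n^n\to\mc F^{\boxtimes n}$. Let $Y$ be the geometric generic fiber of $\Sht_n$, and $\V$ the generic stalk of $\mc F^{\boxtimes n}$. The adjoint of $\gamma_*$ is a map $\gamma^*\colon\V\to H^n(Y)$.

\begin{definition}
The cycle $\gamma$ is an \emph{$n$-parametrization} if $\gamma_*\neq0$.
\end{definition}

Since $\mc F^{\boxtimes n}$ is irreducible, $\gamma_*$ is then surjective. The main result of this section is the following.

\begin{theorem}\label{mod}
An $n$-parametrization exists for every even $n>0$.
\end{theorem}

\begin{lemma}\label{equiv}
For $n$ even, every map $\mu\colon\mc H^n_n\to\mc F^{\boxtimes n}$ is $S_n$-equivariant, where $S_n$ permutes the factors of $\mc F^{\boxtimes n}$ without signs. If $\mu\ne0$, then $\mu([P_o])\ne0$ for some $o$.
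\end{lemma}
\begin{proof}
Suppose $\mu\neq 0$ and $s_i\mu=-\mu$. Over $x_i=x_{i+1}$, the surjection $\mu$ maps the $(-1)$-eigenspace of $s_i$ onto the summand with $\mathrm{Sym}^2\mc F$ in that position. By (S3) this eigenspace is constant along the common leg, and $\mathrm{Sym}^2\mc F$ is not. So every $s_i$ acts trivially on the space of maps. A nonzero $\mu$ therefore maps the joint $(-1)$-eigenspace of the $s_{2i-1}$ onto $(\bigwedge^2\mc F)^{\boxtimes n/2}$. That eigenspace is spanned by the $[P_o]$.
\end{proof}

The next lemma lets us compose correspondences through the non-proper stack $Y$.

\begin{lemma}\label{lift}
Every sufficiently small dense open $Y^\circ\subseteq Y$ has a finite flat cover $\widetilde Y$ which is dense open in a smooth projective $\overline Y$. For any extension $\overline\gamma$ of $\gamma$ to $\overline Y$, the map $\overline\gamma^*\colon\V\to H^n(\overline Y)$ lifts linearly to $H^n_c(\widetilde Y)$. Let $\lambda\colon\V\to H^n_c(Y^\circ)$ be the trace of such a lift, divided by the degree of the cover. Then the composite of $\lambda$ with $H_c^n(Y^\circ)\to H^n(Y)$ is $\gamma^*$. Moreover, the maps $\gamma^*$, as $\gamma$ varies, span a finite-dimensional space.
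\end{lemma}
\begin{proof}
By de Jong's theorem \cite{dJ}, $\overline Y$ exists over a purely inseparable extension of the function field of $U^n_{\overline k}$. Descend everything to a finitely generated field, and let $Z=\overline Y\smallsetminus\widetilde Y$.

Since $\dim Z<n$, the Frobenius eigenvalues on $H^n(Z)$ at closed points of a model are algebraic integers divisible by $p$ \cite[5.2.2]{Del}. The representation $\V$ is irreducible, and at an ordinary point it has an eigenvalue which is a unit above $p$. So $\V$ is not a subquotient of $H^n(Z)$, which gives the lift.

Dually, $\V$ is not a subquotient of $H^n_Z(\overline Y)$. So an equivariant map $\V\to H^n(\overline Y)$ is determined by its restriction to any dense open. Given an open $Y'\subseteq Y$ of finite type, choose an alteration of $\overline Y$ which also compactifies an alteration of $Y'$. On it, the pullback of $\overline\gamma^*$ agrees with the map induced by any extension of $\gamma|_{Y'}$. This proves the claim about $\lambda$. It also shows that $\gamma^*$ is determined by its restriction to $Y^\circ$, which gives the last claim.
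\end{proof}

We call $\gamma$ \emph{nondegenerate} if $\gamma_*\lambda\neq0$. This does not depend on $\lambda$. The graph of the map in (S4) is nondegenerate, since $\gamma_*\lambda$ is multiplication by its degree.

\begin{lemma}\label{nondeg}
For $n$ even, every $n$-parametrization is nondegenerate.
\end{lemma}
\begin{proof}
By (S2) we may work with stalks at a point where $x_{2i-1}=x_{2i}$ for all $i$. The intersection pairing on $\mc H^n_n$ is $S_n$-invariant, as it is so generically. Let $\varepsilon=\prod_i\frac12(1-s_{2i-1})$. Let $\mathsf w\in(\bigwedge^2\mc F)^{\otimes n/2}$ be the generator given by the diagonals of the elliptic curves, and put $\alpha=\lambda\mathsf w$. For every $\alpha'$ we have $\langle\alpha,\alpha'\rangle=(\mathsf w,\gamma_*\alpha')$. By Lemma \ref{equiv} the same holds with $\varepsilon\alpha$ in place of $\alpha$.

Write $\varepsilon\alpha$ as a finite sum $\sum_o f(o)[P_o]$. The $P_o$ are disjoint, with self-intersections $(-2)^{n/2}/\#\mathrm{Aut}(o)$. The numbers $(\mathsf w,\gamma_*[P_o])$ are intersection numbers of cycles, so they are rational, and they are not all zero. Hence $f$ is rational and nonzero, and
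\[
(\mathsf w,\gamma_*\alpha)=\langle\varepsilon\alpha,\varepsilon\alpha\rangle=(-2)^{n/2}\sum_o f(o)^2/\#\mathrm{Aut}(o)\ne0.\qedhere
\]
\end{proof}

Fix a closed point $v\in U$. Let $\TT_m$ be the Hecke correspondence on $Y$ given by all isogenies of colength $m$ at $v$.

\begin{lemma}\label{hecke}
If $\gamma$ is nondegenerate, there are $\mathsf w,\mathsf w'\in\V$ such that $\langle\TT_m\lambda\mathsf w,\lambda\mathsf w'\rangle\ne0$ for infinitely many even $m$. These numbers do not depend on $\lambda$.
\end{lemma}
\begin{proof}
Independence follows from Lemma \ref{lift}, since either $\lambda$ may be replaced by $\gamma^*$. Choose $\mathsf w,\mathsf w'$ so that the number for $m=0$ is nonzero. We have $\sum_m\TT_mz^m=(1-\TT_1z+q_vz^2)^{-1}$, and the $\TT_m\gamma^*$ span a finite-dimensional space. So the generating function of our numbers is rational and vanishes at $z=\infty$. The same holds for its even part, which is nonzero at $z=0$ and so is not a polynomial.
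\end{proof}

\subsection{A Digression on Lagrangian Subbundles}
Let $G,A,B$ be flagged bundles with an isomorphism $\iota\colon\det G\otimes\det A\otimes\det B\cong\omega(\n)$. Define
\[
M=G^-\otimes A^-\otimes B+G^-\otimes A\otimes B^-+G\otimes A^-\otimes B^-+(G\otimes A\otimes B)(-\n).
\]
Near $\n$ it has the basis consisting of $t_i\otimes t_j\otimes t_l$ for $i+j+l\le1$ and $\nu\, t_i\otimes t_j\otimes t_l$ for $i+j+l\ge2$. From this basis one sees two things. First, $\iota$ gives a perfect alternating form on $M$ with values in $\omega$. Second, $M$ is unchanged on replacing $(A,B)$ by $(A(-\frac12\infty),B(\frac12\infty))$.

For an isotropic subbundle $\mc I\subseteq M$, we define a form on $H^0(M/\mc I)$ by $b(s,s')=\langle\partial s,s'\rangle$. Here $\partial s\in H^1(\mc I)$, and we use the map $M/\mc I\to\mc I^\vee\otimes\omega$ and Serre duality. The form is symmetric by the residue theorem, and we put $\beta(s)=\frac12b(s,s)$. For $\mc I\subseteq\mc I'$, the map $H^0(M/\mc I)\to H^0(M/\mc I')$ preserves $\beta$.

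Call a line subbundle of a flagged bundle \emph{transverse} if it is spanned by $t_1$, for a suitable basis, near each point of $\n$. Call it \emph{adapted} if it is transverse, possibly after twisting by $\pm\frac12\infty$. Let $L_1\subset G$, $L_2\subset A$, $L_3\subset B$ be adapted, with quotients $R_1,R_2,R_3$. They define Lagrangian subbundles $\mc L_1=M\cap(L_1\otimes A\otimes B)$, and likewise $\mc L_2,\mc L_3$. We write $\mc L_{ij}$ and $\mc L_{123}$ for their intersections. Locally all of these are spanned by subsets of one basis of $M$, so all their sums and intersections are subbundles. Put $V_j=H^0(M/\mc L_j)$.

Let $A*B=A^-\otimes B+A\otimes B^-$. This is the sheaf of flag-preserving maps $B^\vee\to A$. If $L_1$ is transverse, the local basis gives
\begin{equation}\label{explicit}
V_1=H^0(R_1\otimes(A*B)),\qquad \beta(s)=\pm\langle\det s,e\rangle .
\end{equation}
Here $e\in H^1(L_1R_1^{-1}(-\n))$ is the class of $G^-$ as an extension of $R_1$ by $L_1(-\n)$, and the sign is universal. The formula for $\beta$ holds because $G^-\otimes(A*B)\subseteq M$, so that $\partial s$ is the image of $e\otimes s$. The analogous formula holds for $V_3$.

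\begin{lemma}\label{models}
Let $G,A,B$ range over bounded families. Suppose that $H^1(M/\mc L_1)=0$, and that $\deg L_2$, and then $\deg L_3$, are sufficiently negative.
\begin{enumerate}
\item For $i<j$, the bundle $I_{ij}=H^0(\mc L_i/\mc L_{ij})$ is reducing in $V_j$, with $I_{ij}^\perp=H^0(M/\mc L_{ij})$ and $I_{ij}^\perp/I_{ij}=V_i$. This involves only $L_i$ and $L_j$.
\item The resulting isomorphisms $\rho_{ij}$ satisfy $\rho_{12}\rho_{23}=c\rho_{13}$, for a nonzero constant $c$ depending only on ranks.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The degree conditions give $H^1(M/\mc L_i)=H^1(M/\mc L_j)=H^1(\mc L_i/\mc L_{ij})=0$. The bundle $\mc L_j/\mc L_{ij}$ is Serre dual to $\mc L_i/\mc L_{ij}$. So we have exact sequences
\[
0\to I_{ij}\to H^0(M/\mc L_{ij})\to V_i\to0,\qquad
0\to H^0(M/\mc L_{ij})\to V_j\to I_{ij}^*\to0 .
\]
The map $V_j\to I_{ij}^*$ is induced by $b$, by the definition of $b$. The forms are compatible because $\mc L_{ij}$ lies in both Lagrangians.

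(2) By transitivity, $\rho_{12}\rho_{23}=\rho_J$ for $J=H^0((\mc L_1+\mc L_2)/\mc L_{23})$. Put $I=I_{13}$ and $\mc N=\mc L_{13}/\mc L_{123}$. The line bundle $\mc N$ is very negative, and its Serre dual is $(\mc L_1+\mc L_2)/(\mc L_1+\mc L_{23})$. Also $H^1(\mc L_1/\mc L_{123})=0$, since both $\mc L_1/\mc L_{12}$ and $\mc L_{12}/\mc L_{123}$ are very positive. Put $I_0=H^0(\mc L_1/\mc L_{123})$. Long exact sequences give
\[
I/I_0=H^1(\mc N),\qquad J/I_0=H^0(\mc N^\vee\otimes\omega),
\]
and $b$ induces Serre duality between these. So $I\cap J=I_0$, and Lemma \ref{gauss}(2) applies. The identification $I^\perp/I=J^\perp/J$ is the identity of $V_1$, because $H^0(M/\mc L_{123})$ lies in $(I+J)^\perp$ and surjects onto $V_1$.
\end{proof}

\subsection{Doubling the Number of Legs}

\begin{proposition}\label{double}
Let $n$ be even or $1$. If there is a nondegenerate $n$-parametrization, then there is a $2n$-parametrization.
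\end{proposition}
\begin{proof}
We may assume that the given $\gamma$ is supported where $\deg A_0\equiv d$ modulo $2$. Fix a dense open $Y^\circ$ of finite type, which we will shrink later. Below, $A_\bullet$ is an increasing chain with $\deg A_0=d$, and $B_\bullet$ is a decreasing chain with $\deg B_0=-d$. Their terms range over bounded families containing all lifts of points of $Y^\circ$.

Choose a large even $m$ as in Lemma \ref{hecke}. Put $R_1=\mc O(\frac m2v)$ and $L_1=\omega(\n)R_1^{-1}$. Each $e$ in the finite group
\[
H^1(C,L_1R_1^{-1}(-\n))=H^0(C,\mc O(mv))^*
\]
defines a flagged bundle $G_e$ over $k$ with transverse subbundle $L_1$. We take $m$ so large that $R_1\otimes\bigcap_i(A_i*B_i)$ has no $H^1$ whenever the two chains have the same distinct legs. Fix a bounded family of bundles $G$ containing all the $G_e$ and stable under twisting by $\mathrm{Pic}^0$.

\smallskip\noindent\emph{Step 1: the theta cycle.}
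Let $S$ classify $(G,A,B,\iota)$ in these families. We add trivializations along a large divisor in $U\smallsetminus v$, so that $S$ is a smooth quasi-projective scheme. Let $H$ classify $\iota$ together with chains
\[
G_0\supset G_{1/2}\subset G_1\supset\dots\subset G_n,\qquad A_0\subset\dots\subset A_n,\qquad B_0\supset\dots\supset B_n .
\]
Here $G_{i-1}\supset G_{i-1/2}$ and $A_{i-1}\subset A_i$ are modifications at a leg $x_i$. Similarly $G_{i-1/2}\subset G_i$ and $B_{i-1}\supset B_i$ are modifications at a leg $y_i$. The product of the three determinants does not change along the chain. So we have smooth maps to $S$, defined on an open subscheme of $H$, given by
\[
p_1=(G_0,A_0,B_0),\qquad p_2=(G_n,A_n(-\tfrac n2\infty),B_n(\tfrac n2\infty)).
\]
The fixed locus $H^F$ maps to $\Sht_{2n}\times\Sht_n\times\Sht_n$, with legs $(x_1,y_1,\dots,x_n,y_n)$, $(x_i)$ and $(y_i)$. It is proper and \'etale over an open substack.

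We make two choices, with degrees as in Lemma \ref{models}.
\begin{itemize}
\item On an open subset of the moduli of $A$, we choose a transverse $L_2\subset A$.
\item On an open subset of the moduli of chains $B_\bullet$ with distinct legs, we choose a transverse $L_3\subset B_0$ such that every $B_i$ surjects onto $R_3=B_0/L_3$.
\end{itemize}
Such subbundles exist at any finite set of points, as general sections of a high twist, and they extend to an affine neighborhood. So we may assume that the open subsets contain the images of the generic points of the relevant lifts of $\Sht_n$. We restrict $S$ and $H$ accordingly, and shrink $Y^\circ$ so that all lifts of its points remain.

Put $\Theta=\G(V_2)$. We define $u\colon p_1^*\Theta\to p_2^*\Theta\tw{2n}$ as follows. First apply $\rho_{23}^{-1}$, arriving at $\G(V_3)$ with $V_3=H^0(R_3\otimes(G_0*A_0))$. Then move along the chain by these two maps.
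\begin{itemize}
\item At $x_i$, the sheaves $G_{i-1}*A_{i-1}$ and $G_{i-1/2}*A_i$ contain their intersection with colength one. So the two bundles $V_3$ share a subbundle $W_i$ of corank one, and we apply $\gys\circ\res$.
\item At $y_i$, the inclusion $G_{i-1/2}\subset G_i$ makes one bundle $V_3$ a subbundle of corank two of the next, and we apply $\gys$.
\end{itemize}
The quadratic forms are compatible by \eqref{explicit}. At $x_i$ the extension class of $B$ is unchanged, and at $y_i$ the class of $B_i$ maps to that of $B_{i-1}$. Finally apply $\rho_{23}$, using the subbundle $L_2$ pulled back by $p_2$. This makes sense because the twists at $\infty$ do not change $M$. The total twist is $\tw{2n}$, since $V_2$ has constant rank. We put $z=\tr(u)\in\CH^{2n}(H^F)_\Lambda$.

\smallskip\noindent\emph{Step 2: letting the legs collide.}
Let $H_1\subset H$ be the locus where $x_i=y_i$ and $G_i=G_{i-1}$ for all $i$. Forgetting the $G_{i-1/2}$ makes $H_1$ a $(\PP^1)^n$-bundle over a correspondence $H_2$, on which $G=G_0$ does not move. Both are smooth over $S$. Put $V_3^{(i)}=H^0(R_3\otimes(G*A_i))$.

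On $H_1$ we have $W_i\subset V_3^{(i-1)}\subset V_3^{(i)}$. So the two maps at $x_i=y_i$ compose to $c_1(V_3^{(i-1)}/W_i)$ times the Gysin map of $V_3^{(i-1)}\subset V_3^{(i)}$. The line bundle $V_3^{(i-1)}/W_i$ is $G/G_{i-1/2}$ tensored with a line bundle from $H_2$. It therefore has degree one on the $i$th copy of $\PP^1$ and degree zero on the others. By Proposition \ref{trace}(1), the pushforward of $z|_{H_1^F}$ to $H_2^F$ is $\tr(u_2)$, where
\[
u_2=\rho_{23}\circ\gys\circ\dots\circ\gys\circ\rho_{23}^{-1}.
\]

\smallskip\noindent\emph{Step 3: changing the model.}
On $H_2^F$ the bundle $G$ is defined over $k$. By (T2), we may compute $\tr(u_2)$ over $G=G_e$ after restricting to that fiber, where $L_1$ is available. Conjugate $u_2$ by $\rho_{12}$. By Lemma \ref{models}(2), we obtain a nonzero constant times $\rho_{13}\circ\gys\circ\dots\circ\gys\circ\rho_{13}^{-1}$.

Put $V_1^{(i)}=H^0(R_1\otimes(A_i*B_i))$. The reducing subbundle of $V_3^{(i)}$ is $I^{(i)}=H^0(L_1\otimes A_i^-\otimes R_3)$. Clearly $I^{(i)}\cap V_3^{(i-1)}=I^{(i-1)}$, and this has corank one in $I^{(i)}$.

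A section of $V_3^{(i)}$ lies in $I^{(i)\perp}$ exactly when its image in $H^0(R_1\otimes A_i\otimes R_3)$ lifts to $V_1^{(i)}$. Both $V_1^{(i-1)}$ and $V_1^{(i)}$ lie in $H^0(R_1\otimes(A_i*B_{i-1}))$. This space injects into $H^0(R_1\otimes A_i\otimes R_3)$, because $L_3$ is very negative. Hence
\[
\bigl(V_3^{(i-1)}\cap I^{(i)\perp}\bigr)/I^{(i-1)}=V_1^{(i-1)}\cap V_1^{(i)} .
\]
The right side has corank one in $V_1^{(i-1)}$. Counting ranks, we see that $V_3^{(i-1)}\to I^{(i)*}$ is surjective.

By Lemma \ref{gauss}(1), the $i$th Gysin map becomes $\gys\circ\res$ through $V_1^{(i-1)}\cap V_1^{(i)}$. As the legs are distinct, transverse base change turns the whole composite into $\gys\circ\res$ through $W=\bigcap_iV_1^{(i)}$.

\smallskip\noindent\emph{Step 4: the Fourier expansion.}
The scheme $W^F$ classifies flag-preserving maps of shtukas $s\colon B_\bullet^\vee\to A_\bullet\otimes R_1$. On it, $\det s$ is locally constant with values in $H^0(C,\mc O(mv))$. Let $Z_f$ be the pushforward of the part of $[W^F]$ where $\det s=f$. It does not depend on $e$. By Proposition \ref{trace}(2) and \eqref{explicit}, our trace is a nonzero constant times
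\[
\sum_f\psi(\pm\langle f,e\rangle)\,Z_f .
\]
When $f$ is the canonical section $1$, the map $s$ is an isogeny of colength $m$ at $v$, and $\iota$ is determined by $s$. This part of $W^F$ is \'etale over the moduli of $B_\bullet$, so it is smooth of the expected dimension. Thus $Z_1$ pushes forward to a positive multiple of $\TT_m$.

Now choose $\lambda$ as in Lemma \ref{lift}. The function $f\mapsto\langle Z_f,\lambda\mathsf w\otimes\lambda\mathsf w'\rangle$ is nonzero at $f=1$. So its Fourier transform is nonzero at some $e$.

Let $o\in\Sht_0$ be the image of this $G_e$. The lifts of $o$ are the bundles $G_e\otimes\mc J$ with $\mc J\in\mathrm{Pic}^0(k)$, with any trivialization. For each of them, run Steps 3 and 4 with the subbundle $L_1\otimes\mc J$. Absorbing $\mc J$ into $A_\bullet$ shows that each contributes the same nonzero number. Hence the pushforward of $z$ to $\Sht_{2n}\times\Sht_n\times\Sht_n$ pairs nontrivially with $[P_o]\otimes\lambda\mathsf w\otimes\lambda\mathsf w'$ at the generic point of the diagonal $x=y$.

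\smallskip\noindent\emph{Step 5: conclusion.}
Spread out $\overline Y$ and $\overline\gamma$ over a dense open $\Omega\subseteq U^n_{\overline k}$, up to a universal homeomorphism. Over $\Omega\times\Omega$, pull the last two factors of our cycle back to $\widetilde Y\times\widetilde Y$, and extend to $\overline Y\times\overline Y$ by closure. Compose with $\overline\gamma\boxtimes\overline\gamma$, divide by the degrees of the covers, and take the closure again. We obtain a cycle $\gamma'$ of codimension $2n$ on $\Sht_{2n}\times_{U^{2n}}\mc E^{2n}$.

By construction of $\lambda$, the pairing of $\gamma'_*[P_o]$ with $\mathsf w\otimes\mathsf w'$ is, up to sign, the nonzero number found in Step 4. So $\gamma'_*\ne0$. Writing $\gamma'$ as a $\Lambda$-linear combination of rational cycles gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mod}]
By (S4), Proposition \ref{double} and Lemma \ref{nondeg}, an $n$-parametrization $\gamma$ exists when $n$ is a power of $2$. Restrict $\gamma$ to the $\PP^1$-bundle of (S3) over $x_{n-1}=x_n=x$, for a point $x\in U(\overline k)$. Push forward, and contract with the diagonal of $\mc E_x\times\mc E_x$. By Lemma \ref{equiv}, the result is an $(n-2)$-parametrization.
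\end{proof}

\section{The Determinant Cycle}

We now prove the results of the introduction, starting with a twisted version of Theorem \ref{A}.

\subsection{Orientations and Weight Complexes}
Over an algebraically closed field, let $\Mot$ be the category of homological motives with rational coefficients. Consider a motive of weight zero with a nondegenerate symmetric algebraic pairing. We call it \emph{oriented} if the top exterior power of its realization is algebraic. The square of this line is always algebraic. So $T'\oplus T'$ is always oriented, and if two of $T'$, $T''$, $T'\oplus T''$ are oriented, then so is the third.

Let $\DM_{\le1}$ be the thick subcategory of motives generated by Tate twists of motives of curves. Let $\mc A\subset\Mot$ consist of sums of twists of the unit and of $h^1$ of abelian varieties. The category $\mc A$ is semisimple. We use the following facts.
\begin{itemize}
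\item There is a symmetric monoidal triangulated weight complex functor $t$ from constructible motives to $K^b(\Mot)$ \cite{Bon,Aok}. The realization of $t(\mathsf M)$ computes the weight graded pieces of the realization of $\mathsf M$. The functor $t$ sends $\DM_{\le1}$ into $K^b(\mc A)$.
\item For a smooth projective surface $X$, the space $T(X)$ is the realization of a summand $\mathsf T(X)$ of $h(X)\tw1$ whose complement lies in $\DM_{\le1}$ \cite{KMP}.
\end{itemize}
Since $T(X)$ contains no nonzero algebraic class, there are no nonzero maps in $\Mot$, in either direction, between $\mathsf T(X)$ and objects of $\mc A$.

\subsection{The Twisted Case}
We keep the assumptions of \S\ref{sec3}. Fix distinct points $a_0,x_0\in U(\overline k)$. Let $\mc O$ be the henselization of $C_{\overline k}$ at $a_0$, let $a\in C(\mc O)$ be the tautological point, and let $\kappa$ be an algebraic closure of the fraction field. As $p$ is odd, $\mc O_C(a+a_0)$ has a square root $\mc J$ on $C_{\mc O}$ specializing to $\mc O_C(a_0)$. It defines a double cover $C'\to C_{\mc O}$ branched along $a+a_0$. The special fiber of $C'$ consists of two copies of $C$ meeting at $a_0$.

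Let $\chi$ be the quadratic character of $C'_\kappa$, and put $U'=U_\kappa\smallsetminus\{a,a_0\}$. The surface $X'=X\times_CC'_\kappa$ is smooth and projective. Let $H_\chi$ be the image of $H^1_c(U',\mc F\otimes\chi)$ in $H^2(X')$. It is the sum of the anti-invariant part $T(X')^-$ and a space of divisor classes. By the Grothendieck--Ogg--Shafarevich formula, its dimension is
\[
N=4g+\deg\n .
\]

\begin{proposition}\label{twisted}
The line $\bigwedge^NH_\chi$ is algebraic. Hence $T(X')^-$ is oriented.
\end{proposition}
\begin{proof}
Choose $\epsilon\in\{0,1\}$ so that $n=N+\epsilon$ is even. Let $\gamma$ be an $n$-parametrization, supported on one parity.

\smallskip\noindent\emph{Step 1: shtukas map onto the determinant.}
We work over $\kappa$, with the first $N$ legs in $U'$. If $\epsilon=1$, the last leg is fixed at $x_0$.

For any lisse sheaf $\mc V$ on $U$, the group $H^j_c(U',\mc V\otimes\chi)$ vanishes for $j\ne1$, since inertia at $a$ acts by $-1$. By (S2) and the K\"unneth formula, $H^j_c(U'^N,-\otimes\chi^{\boxtimes N})$ vanishes for $j\neq N$ on all subquotients of the sheaves $\mc H^i_n$. So the Leray spectral sequence degenerates, and $\gamma$ induces a surjection
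\[
H_c^{n+N}(\Sht_n,\chi^{\boxtimes N})\twoheadrightarrow H_\chi^{\otimes N}\otimes\mc F_{x_0}^{\otimes\epsilon}.
\]
By Lemma \ref{equiv} it is $S_N$-equivariant. On the right the action carries the Koszul sign, since each $H_\chi$ arises in degree one.

Pass to a lift of $\Sht_n$ with increasing chains, and let $Z^\circ$ be the stack obtained by forgetting $A_1,\dots,A_{N-1}$. The local system $\chi^{\boxtimes N}$ descends to a local system $\chi^{(N)}$ on $Z^\circ$. Taking invariants and using (S3), we get a surjection
\begin{equation}\label{onto}
H_c^{n+N}(Z^\circ,\chi^{(N)})\twoheadrightarrow\textstyle\bigwedge^NH_\chi\otimes\mc F_{x_0}^{\otimes\epsilon}.
\end{equation}
It remains surjective when $A_0$ is restricted to a large bounded family, and we make this restriction.

Let $\mc B$ classify such $A_0$ together with a subsheaf $A_N\subseteq F^*A_0(\frac n2\infty)$ of colength $\epsilon$ at $x_0$. Let $\mc R$ be the rank four bundle of flag-preserving maps $A_0\to A_N$. Let $Z\to\mc B$ classify global sections $\sigma$ of $\mc R$ which are invertible at $a$ and $a_0$. Then $Z^\circ\subseteq Z$ is the open substack where $\sigma$ is also invertible along $\n$. The local system $\chi^{(N)}$ extends to $Z$, through the divisor of $\det\sigma$.

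The map \eqref{onto} is induced by a cycle on the product of $X'^N\times\mc E_{x_0}^\epsilon$ with the double cover of $Z^\circ$ defined by $\chi^{(N)}$. Taking its closure gives a morphism of motives
\begin{equation}\label{morph}
h_c(Z,\chi^{(N)})\to h(X'^N\times\mc E_{x_0}^\epsilon)
\end{equation}
whose realization projects onto $\bigwedge^NH_\chi\otimes\mc F_{x_0}^{\otimes\epsilon}$.

\smallskip\noindent\emph{Step 2: Poisson summation.}
We claim that the source of \eqref{morph} lies in $\DM_{\le1}$. Put $\mc D=\det A_N\otimes\det A_0^{-1}$. By Weil reciprocity, $\chi^{(N)}$ is the Kummer sheaf obtained from a square root of $\det\sigma(a)\cdot\det\sigma(a_0)$. Here this product is viewed as a section of the square of the Deligne pairing $\langle\mc D,\mc J\rangle$. In particular $\chi^{(N)}$ is pulled back from a rank one motive $\mc K$ on the invertible locus of $\mc R_a\oplus\mc R_{a_0}$.

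Choose a large effective divisor $D$ disjoint from $a,a_0$. Then $V^0=H^0(\mc R(D))$ is a vector bundle on $\mc B$, and evaluation $\mathrm{ev}\colon V^0\to\mc R_a\oplus\mc R_{a_0}$ is surjective. Let $\partial\colon V^0\to V^1=H^0(\mc R(D)/\mc R)$ be the polar part. Consider the motive
\[
\mathrm{ev}^*\mc K\otimes\AS(\xi(\partial\sigma))
\]
on the stack of $(\sigma,\xi)\in V^0\times V^{1*}$ with $\mathrm{ev}(\sigma)$ invertible. We compute its compactly supported motive in two ways, up to twists $\tw j$.

Integrating first over $\xi$ gives $h_c(Z,\chi^{(N)})$.

Integrating first along $\ker(\mathrm{ev})$ restricts $\xi$ to
\[
H^1(\mc R(-a-a_0))^*=H^0(\mc R^\vee\otimes\omega(a+a_0)).
\]
By the residue theorem, the phase is then minus the pairing of $\mathrm{ev}(\sigma)$ with the residues of $\xi$. So at each of $a$ and $a_0$, it remains to integrate $\chi_2(\det\sigma)\otimes\AS(\operatorname{trace}\xi_0\sigma)$ over $\sigma\in\mathrm{GL}_2$. Here $\chi_2$ is the quadratic Kummer motive and $\xi_0$ is minus the residue.
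\begin{itemize}
\item If $\xi_0$ is singular, it is fixed by a one-parameter subgroup of determinant one-to-one onto $\mathbb G_m$. The integral vanishes, because $h_c(\mathbb G_m,\chi_2)=0$.
\item If $\xi_0$ is invertible, we may assume $\xi_0=1$. The big Bruhat cell contributes zero, as one sees by integrating along the unipotent radical. The Borel subgroup contributes $\G(\mathbb A^2,x^2+y^2)\tw{-1}$, which is $\Lambda\tw{-2}$ at geometric points.
\end{itemize}
Thus $h_c(Z,\chi^{(N)})\cong h_c(Z^\vee,\mc K')$. Here $Z^\vee\to\mc B$ classifies sections $\xi$ of $\mc R^\vee\otimes\omega(a+a_0)$ which are invertible at $a$ and $a_0$, and $\mc K'$ is a constructible motive which is Tate at geometric points.

Under the trace pairing, $\mc R^\vee$ is the bundle of flag-preserving maps $A_N\to wA_0$. So $\det\xi$ is a nonzero section of $\mc D^{-1}\otimes\omega^2(2a+2a_0+\n)$. This line bundle has degree $-N+4g+\deg\n=0$. Hence $\xi$ is an isomorphism, and $Z^\vee$ classifies inclusions
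\[
wA_0\otimes\omega(a+a_0)\subseteq F^*A_0(\tfrac n2\infty)
\]
of colength $\epsilon$ at $x_0$. This is the Frobenius fixed locus of a correspondence which is smooth of relative dimension $\epsilon$. It is therefore a smooth Deligne--Mumford stack of finite type and of dimension $\epsilon\le1$. This proves the claim with coefficients in $\Lambda$, and so with coefficients in $\Q$.

\smallskip\noindent\emph{Step 3: conclusion.}
Applying $t$ to \eqref{morph}, we find an object of $\mc A$ with a nonzero map to the motive of $\bigwedge^NH_\chi\otimes\mc F_{x_0}^{\otimes\epsilon}$. If $\epsilon=0$, this object may be taken to be the unit, and we are done.

If $\epsilon=1$, we obtain a nonzero algebraic map $H^1(J)\otimes H^1(\mc E_{x_0})(1)\to\bigwedge^N(H_\chi(1))$, for some abelian variety $J$. Galois acts on the target through $\pm1$, since $H_\chi(1)$ is orthogonal. Over a sufficiently large finitely generated field of definition, the map is therefore an invariant linear form. By Tate and Zarhin \cite{Tat66b,Zar}, the source is semisimple and its invariants are spanned by divisor classes. So the form is nonzero on a divisor class, whose image is the required algebraic class.
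\end{proof}

\subsection{Removing the Twist}\label{untwist}

\begin{proof}[Proof of Theorem \ref{A} when $E$ is not isotrivial]
The statement is geometric, so we may enlarge $k$. Suppose first that $E$ has a place of multiplicative reduction. We may assume it is rational and split, so that Proposition \ref{twisted} applies.

Put $\mathsf N=\mathsf T(X')\oplus\mathsf T(X_\kappa)$. Its realization is $T\oplus T\oplus T(X')^-$, so it is oriented. If $r'$ is its rank, there is a map of Chow motives $\mathbf 1\to\bigwedge^{r'}\mathsf N$ which is an isomorphism in realization.

Let $\Psi$ be the motivic nearby cycles functor over $\mc O$. It is monoidal and commutes with realization \cite{Ayo}. The family $X\times_CC'$ is smooth over $\mc O$ except along the curve $X_{a_0}$ above the node. So there is a triangle
\[
h_c(\overline X\smallsetminus X_{a_0})^{\oplus2}\to\Psi h(X')\to h(X_{a_0})\otimes\mathsf P .
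\]
Here $\mathsf P$ is the stalk of the nearby cycles of $C'$ at its node, which is mixed Tate. The complement of $\mathsf T(X')$ in $h(X')\tw1$ consists of Tate motives and twists of $h^1(C'_\kappa)$, so its nearby cycles lie in $\DM_{\le1}$.

Thus $\Psi\mathsf N$ is obtained from $\mathsf T(\overline X)^{\oplus3}$ by a chain of morphisms with cones in $\DM_{\le1}$. There are no maps between $\mathsf T(\overline X)$ and $\mc A$, and $\mc A$ is semisimple. It follows that
\[
t\Psi\mathsf N\cong\mathsf T(\overline X)^{\oplus3}\oplus\bigoplus\nolimits_j\mathsf A_j[-j],\qquad \mathsf A_j\in\mc A .
\]
Each summand has realization in total degree zero. The top exterior power of each $\mathsf A_j[-j]$ is a shifted Tate motive, because the top cohomology of an abelian variety is algebraic. Applying $t\Psi$ to $\mathbf 1\to\bigwedge^{r'}\mathsf N$, we conclude that $T^{\oplus3}$ is oriented. Hence $T$ is oriented.

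In general, $j(E)$ has a pole. So there is a quadratic extension $K_1/K$ such that both $E_{K_1}$ and the corresponding twist $E'$ have a place of multiplicative reduction, unless $E$ already has one. The transcendental motive for $E_{K_1}$ is the sum of those for $E$ and $E'$. The first and third are oriented, so the second is too.
\end{proof}

\subsection{From Determinants to Divisors}\label{final}
The last step is linear algebra. The operator $\varphi$ is orthogonal on $T$, so $\theta=\varphi-\varphi^{-1}$ is skew-adjoint, with
\[
\ker\theta=\ker(\varphi^2-1).
\]
The graph of Frobenius and its transpose show that the alternating form $(x,\theta y)$ is an algebraic class $\vartheta\in\bigwedge^2T$.

If $E$ is isotrivial, $X$ is dominated by a product of curves, so $\ker\theta=0$ by Tate's theorem \cite{Tat66b}. Then $\vartheta^{r/2}$ spans $\bigwedge^rT$. This completes the proof of Theorem \ref{A}.

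\begin{proof}[Proof of Theorem \ref{B}]
After replacing $k$, we may assume $[k':k]=2$. The corank of $\mathrm{Br}(X_{k'})[\ell^\infty]$ is then $\dim\ker\theta$. Suppose it equals $1$. Then $\vartheta$ has rank $r-1$, so $r$ is odd and $\vartheta^{(r-1)/2}\neq0$ in $\bigwedge^{r-1}T$.

Contract this class against the algebraic generator of $\bigwedge^rT$ from Theorem \ref{A}. We obtain a nonzero algebraic class in $T$. This is a contradiction, since $T$ is orthogonal to the divisor classes and the intersection form on them is nondegenerate.

Under the hypothesis of the second statement, the corank is at most $1$, so it is $0$. The conclusions follow from \cite{Tat66a,Mil75}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We have $\Sha(E/K')\cong\mathrm{Br}(X_{k'})$. The Selmer corank is the rank plus the corank of $\Sha(E/K')[\ell^\infty]$, and it is at most the analytic rank. So the corank of $\Sha$ is at most $1$, and hence is $0$ by Theorem \ref{B}. This implies the full conjecture \cite{Tat66a,Mil75}. For the last statement, the hypothesis on $L(E/K,s)$ says that $-1$ is not an eigenvalue of $\varphi$ on $T$. Then $\ker(\varphi-1)=\ker\theta$, and the same argument applies over $K$.
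\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Let $T_1$ be the transcendental part for $E_{K_1}$, and put $T_\tau=(T_1\otimes\tau)^\Gamma$. If $\tau=\Q[\Gamma/\Gamma']$, this is the transcendental part for $E$ over $K_1^{\Gamma'}$, which is oriented by Theorem \ref{A}. So $T_\tau$ is oriented for every difference of permutation representations. The proof of Theorem \ref{B} now shows that the invariants of $\mathrm{Gal}(\overline k/k')$ in $T_\tau$ are not one-dimensional.

The $L$-function is the characteristic polynomial of Frobenius on
\[
T_\tau\oplus(E(K_1\overline k)\otimes\tau)^\Gamma\otimes\Ql ,
\]
when $E$ is not isotrivial. A simple zero cannot come from the first summand, so it comes from the second. In the isotrivial case the claim follows from Tate's theorem.
\end{proof}

\end{document}
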